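\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\vf}{\varphi}
\newcommand{\ob}{{\bar 1}}
\newcommand{\Zb}{\bar Z}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Obstruction Flat CR Structures on Contact $3$-Manifolds]{Obstruction Flat CR Structures on Every Closed Contact $3$-Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The CR obstruction function $\cO$ controls the boundary regularity of the Cheng--Yau solution of Fefferman's equation. In dimension $3$ it vanishes exactly when the Fefferman metric is Bach flat. Curry and Ebenfelt proved that the standard CR $3$-sphere is an isolated solution of $\cO\equiv0$. We show that globally the equation is flexible. Every closed co-oriented contact $3$-manifold, including the standard contact sphere, carries infinitely many smooth obstruction flat CR structures that are not spherical on any open set, and such structures are $L^p$ dense among all CR structures for $p<\infty$. We first construct CR structures with $\cO<0$. We then show that each of these is a $C^1$ limit of obstruction flat structures, by adding high frequency waves of the same kind that are obstructed on the standard sphere.
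\end{abstract}
\maketitle

\section{Introduction and Main Results}

The complete K\"ahler--Einstein metric of a smoothly bounded strictly pseudoconvex domain in $\C^n$ has potential $-\log u$, where $u$ is the Cheng--Yau solution \cite{CY} of Fefferman's Monge--Amp\`ere equation \cite{Fef}. The boundary expansion of $u$ contains logarithms \cite{LM}, and Graham \cite{Gra} showed that all of them disappear once the first coefficient vanishes on the boundary. This coefficient is a local CR invariant, the \emph{obstruction function} $\cO$. It is defined on any strictly pseudoconvex CR manifold, and the manifold is called \emph{obstruction flat} if $\cO\equiv0$. In dimension $3$ this condition is the Bach flat equation for the Lorentzian Fefferman metric; see \cite{CE3}.

Spherical CR manifolds are obstruction flat. There are many other local examples \cite{Gra}, and there are compact non-spherical circle bundles with $\cO\equiv0$ in dimensions $5$ and higher \cite{EXX}. For compact $3$-manifolds, on the other hand, a series of theorems says that obstruction flatness forces sphericity. Ebenfelt \cite{Eb} proved this in the presence of a transverse symmetry. Curry and Ebenfelt extended it to arbitrary infinitesimal symmetries \cite{CE1} and to approximately tangent holomorphic vector fields \cite{CE2}, and it was recently verified for real ellipsoids in $\C^2$ \cite{GKLS}. Our starting point is \cite{CE3}, where it is proved for all abstract CR structures near the standard one on $S^3$. That paper asks whether there are non-spherical compact solutions, and it leaves open whether its rigidity theorem holds globally on $S^3$.

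We show that it does not, and that the equation imposes no restriction on the underlying manifold or contact structure. All CR structures in this paper are $C^\infty$ and strictly pseudoconvex, and all contact structures are co-oriented.

\begin{theorem}\label{thm:main}
Every closed contact $3$-manifold $(M,H)$ carries infinitely many pairwise inequivalent obstruction flat CR structures that are not spherical on any open set. Moreover, given any CR structure $J$ on $(M,H)$, there is a sequence of such structures whose deformation tensors $\vf_k$ relative to $J$ satisfy
\[
\sup|\vf_k|\le c_*\qquad\text{and}\qquad \|\vf_k\|_{L^p}\to0\quad\text{for all }p<\infty,
\]
where $c_*<1$ is a universal constant.
\end{theorem}

Every closed orientable $3$-manifold has a contact structure \cite{Mar}, and hence an obstruction flat CR structure. This includes manifolds, such as $T^3$, that have no spherical CR structure at all \cite{Gol}. For the sphere we obtain:

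\begin{corollary}\label{cor:sphere}
The standard contact $3$-sphere carries non-spherical obstruction flat CR structures arbitrarily $L^p$ close to the standard one. Their Fefferman metrics are Bach flat Lorentzian metrics on $S^3\times S^1$ that are not conformally flat on any open set.
\end{corollary}

The proof uses the mechanism behind the rigidity theorem of \cite{CE3}. The linearized equation on the sphere has an infinite dimensional space of nontrivial solutions, and these fail to integrate because each contributes a positive amount to $\int\cO$ at second order. At high frequency such solutions can be localized, and so can be placed on any CR manifold. Their positive contribution can then be used to cancel a negative obstruction function.

\begin{theorem}\label{thm:approx}
Let $(M,H,J_0)$ be a closed CR $3$-manifold with $\cO<0$ everywhere. Then $J_0$ is the $C^1$ limit of a sequence of obstruction flat CR structures on $(M,H)$. Their Cartan tensors $Q$ are transverse to the zero section, and the CR invariant $\int_M|Q|\,\theta\wedge d\theta$ tends to infinity along the sequence.
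\end{theorem}

It remains to find structures with $\cO<0$. On the sphere the known integral identities rule out the obvious candidates; for instance $\int\cO\,\theta\wedge d\theta=0$ whenever $\theta$ is torsion free. Nevertheless we have:

\begin{theorem}\label{thm:negative}
There is a universal constant $c<1$ with the following property. For every closed CR $3$-manifold $(M,H,J_0)$ and every $\epsilon>0$, there is a CR structure on $(M,H)$ with $\cO<0$ everywhere whose deformation tensor relative to $J_0$ satisfies $\sup|\vf|\le c$ and $\|\vf\|_{L^1}<\epsilon$.
\end{theorem}

Theorem \ref{thm:main} follows at once from Theorems \ref{thm:approx} and \ref{thm:negative}, the structures being distinguished by $\int|Q|$.

\begin{remark}
Our waves are the analogs of the nonembeddable deformations in \cite{CE3}, and we do not claim that the resulting structures are embeddable. In particular we do not settle the strong Ramadanov conjecture for domains in $\C^2$ \cite{CE1,GKLS}. Corollary \ref{cor:sphere} shows that its counterpart for abstract CR structures on the standard contact sphere is false.
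\end{remark}

Several ideas come from elsewhere. Replacing a source term by high frequency waves is the backreaction phenomenon of general relativity \cite{Bur,HL,Tou}. The waves are built from the approximately holomorphic sections of Ibort, Mart\'inez-Torres and Presas \cite{IMP}, which extend Donaldson's construction \cite{Don} to contact manifolds. The final iteration is modeled on H\"ormander's proof of the Nash--Moser theorem \cite{Hor}. Deducing Theorem \ref{thm:negative} from a single example follows Lohkamp's strategy for negative Ricci curvature \cite{Loh}. That example uses surfaces which pinch along cusps, a degeneration studied by Chen \cite{Chen}.

The paper is organized as follows. Sections \ref{sec:ph} and \ref{sec:heis} contain the variational formulae and the charts that we need. In Section \ref{sec:sphere} we construct a CR structure on $S^3$ with $\cO<0$, and in Section \ref{sec:spread} we deduce Theorem \ref{thm:negative}. The remaining sections are independent of these two and prove Theorem \ref{thm:approx}. We construct approximate solutions in Section \ref{sec:approx}, study the linearized equation on the Heisenberg group in Section \ref{sec:model} and on $M$ in Section \ref{sec:linear}, and solve the nonlinear equation in Section \ref{sec:exist}.

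\section{Pseudohermitian Structures and the Linearized Obstruction Operator}\label{sec:ph}

We follow the conventions of \cite{CE3}, but always use unitary admissible coframes. Writing $A=A_{11}$, the structure equations are
\begin{equation}\label{eq:structure}
d\theta=i\theta^1\wedge\theta^\ob,\qquad d\theta^1=\theta^1\wedge\omega+\bar A\,\theta\wedge\theta^\ob,\qquad d\omega\equiv R\,\theta^1\wedge\theta^\ob \mod\theta,
\end{equation}
with $\bar\omega=-\omega$. The Cartan tensor $Q=Q_{11}$ and the obstruction function are
\begin{equation}\label{eq:QO}
Q=-\tfrac16\nabla_1^2R-\tfrac i2RA+\nabla_0A+\tfrac{2i}3\nabla_1\nabla_\ob A,\qquad 3\cO=\nabla_\ob^2Q-i\bar AQ .
\end{equation}
The function $\cO$ is real. If $\theta$ is replaced by $e^\Upsilon\theta$, then $Q$ and $\cO$ are multiplied by $e^{-2\Upsilon}$ and $e^{-3\Upsilon}$ respectively \cite[\S3]{CE1}. The structure is spherical on an open set exactly when $Q$ vanishes there. Any other CR structure on $(M,H)$ is spanned by $Z_1+\vf Z_\ob$ for a unique \emph{deformation tensor} $\vf$ with $|\vf|<1$.

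\begin{lemma}\label{lem:lin}
If $\theta$ is fixed and the CR structure varies by $\dot Z_1=\psi Z_\ob$, then
\begin{equation}\label{eq:lin}
\dot\cO=\tfrac23\re\big((\nabla_1^2+iA)E\psi+B_Q\psi\big),
\end{equation}
where, with $V=-i\bar A$,
\begin{align*}
6E\psi&=\nabla_\ob^4\psi+10\nabla_\ob(V\nabla_\ob\psi)+(3\nabla_\ob^2V+9V^2)\psi,\\
B_Q\psi&=\nabla_\ob(\psi\nabla_1\bar Q)+\nabla_1(\psi\nabla_\ob\bar Q+2\bar Q\nabla_\ob\psi)-i\bar Q\nabla_0\psi .
\end{align*}
The variation of the operator $E$ is conjugate linear in $\psi$.
\end{lemma}

\begin{proof}
In this proof a prime denotes the part of a variation that is complex linear in $\psi$. Then $(\theta^1)'=0$ and $(\theta^\ob)'=-\psi\theta^1$. From \eqref{eq:structure} and its conjugate we get (cf.\ \cite{CL})
\begin{equation}\label{eq:var}
\omega'=\psi_{,\ob}\,\theta^1-\bar A\psi\,\theta,\qquad A'=-\psi_{,0},\qquad (\bar A)'=0,\qquad R'=-\psi_{,\ob\ob}-i\bar A\psi .
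\end{equation}
On tensors for which $\nabla=d-k\omega$ this gives $\nabla_\ob'=0$, $\nabla_1'=\psi\nabla_\ob-k\psi_{,\ob}$ and $\nabla_0'=k\bar A\psi$. Hence
\[
(\bar Q)'=\big(-\tfrac16\nabla_\ob^2+\tfrac i2\bar A\big)R'-2\bar A^2\psi-\tfrac{2i}3\nabla_\ob\big(\psi\nabla_\ob\bar A+2\bar A\nabla_\ob\psi\big)=E\psi .
\]
Since $\cO$ is real, $\dot\cO=2\re\cO'$ and $3\cO=(\nabla_1^2+iA)\bar Q$. The same rules give $(\nabla_1^2+iA)'\bar Q=B_Q\psi$, which proves \eqref{eq:lin}. Finally $E'=0$, because $E$ involves only $\nabla_\ob$ and $\bar A$.
\end{proof}

\section{The Heisenberg Group and Normal Charts}\label{sec:heis}

Let $\HH=\C\times\mathbb R$ be the Heisenberg group, with points $x=(z,t)$ and
\[
\theta_0=dt+\tfrac i2(z\,d\bar z-\bar z\,dz),\qquad Z=\partial_z+\tfrac i2\bar z\,\partial_t,\qquad \Lambda=[Z,\Zb]=-i\partial_t .
\]
We write $\delta_r(z,t)=(rz,r^2t)$ and $\jx=1+|x|$, where $|x|$ is the Carnot--Carath\'eodory distance to $0$. The symbol $\nabla^k$ stands for horizontal derivatives of order $k$. A \emph{rigid motion} is a rotation in $z$ followed by a left translation.

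Let $Q[\vf]$ and $\cO[\vf]$ be the invariants of the structure spanned by $Z+\vf\Zb$, computed with $\theta_0$ and the frame $(Z+\vf\Zb)/\sqrt{1-|\vf|^2}$. They are smooth functions of the $\nabla^k\vf$ with $k\le4$ and $k\le6$ respectively, and
\begin{equation}\label{eq:scale}
Q[\vf\circ\delta_r]=r^4\,Q[\vf]\circ\delta_r,\qquad \cO[\vf\circ\delta_r]=r^6\,\cO[\vf]\circ\delta_r .
\end{equation}
By Lemma \ref{lem:lin} the linearization of $\cO$ at $\vf=0$ is $L\psi=\frac19\re Z^2\Zb^4\psi$.

We call a bounded function $\sigma\not\equiv0$ a \emph{wave} if $\Zb\sigma=0$ and $\Lambda\sigma=\sigma$. Thus $\sigma$ is $e^{it-|z|^2/2}$ times an entire function of $z$. Cauchy's estimates and left invariance give $\sup|\nabla^k\sigma|\le C_k\sup|\sigma|$. The next lemma is the local form of the positivity found in \cite{CE3}.

\begin{lemma}\label{lem:second}
If $\sigma$ is a wave, then $Q[\epsilon\sigma]=\epsilon\sigma+O(\epsilon^2)$ and
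\[
\cO[\epsilon\sigma]=\tfrac13\epsilon^2\big(|\sigma|^2+\re\partial_zG\big)+O(\epsilon^3),
\]
where $G$ is independent of $t$ and $|\nabla^kG|\le C_k\sup|\sigma|^2$.
\end{lemma}

\begin{proof}
By \eqref{eq:var}, at $\epsilon=0$ we have $\dot R=0$ and $\dot A=-i\sigma$, so $\dot Q=\sigma$. Write $E=\frac16\Zb^4+\epsilon E_1+O(\epsilon^2)$. Since $\Zb\sigma=0$, formula \eqref{eq:lin} gives
\[
\partial_\epsilon\cO[\epsilon\sigma]=\tfrac23\epsilon\re(Z^2E_1\sigma+B_\sigma\sigma)+O(\epsilon^2),\qquad B_\sigma\sigma=|\sigma|^2+Z\Zb|\sigma|^2 .
\]
The coefficients of $E_1$ are conjugate linear in $\sigma$, so $E_1\sigma$ is independent of $t$. Take $G=ZE_1\sigma+\Zb|\sigma|^2$.
\end{proof}

We need the first few terms of the Chern--Moser normal form \cite{CM}, in the following version.

\begin{lemma}\label{lem:normal}
Let $\vf$ be a deformation tensor defined near $0\in\HH$. There is a contact diffeomorphism $\Psi$, fixing $0$ and supported in a prescribed neighborhood of $0$, such that the pulled back structure has deformation tensor
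\[
\tilde\vf=\tfrac14\overline{Q[\tilde\vf](0)}\;\bar z^4+O(|x|^5).
\]
The map $\Psi$ depends smoothly on $(\nabla^k\vf(0))_{k\le4}$ and is the identity when this jet vanishes.
\end{lemma}

\begin{proof}
We use time one flows of contact Hamiltonians, cut off away from $0$. A quadratic Hamiltonian in $z,\bar z$ removes $\vf(0)$. If $\vf=O(|x|^k)$ with $k\ge1$, a real polynomial Hamiltonian $f$ of weight $k+2$ changes $\vf$ by $\pm iZ^2f+O(|x|^{k+1})$. The real polynomials of weights $1,\dots,6$ form spaces of dimensions $2,4,6,9,12,16$. The kernel of $Z^2$ on real functions is $\mathfrak{su}(2,1)$, whose parts of weights $3,4,5,6$ have dimensions $2,1,0,0$. So $f\mapsto iZ^2f$ is onto the complex polynomials of weight $k$ for $k=1,2,3$, and has real codimension $2$ for $k=4$. The linearization of $Q$ vanishes on the range of this map and sends $a\bar z^4$ to $4\bar a$, so $\C\bar z^4$ is a complement.
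\end{proof}

Now let $(M,H,J_0)$ be a closed CR $3$-manifold with contact form $\theta$. By Darboux's theorem and Lemma \ref{lem:normal} there are contact charts $\Phi_p:U\to M$, $p\in M$, on a fixed ball $U\subset\HH$, with the following properties. We have $\Phi_p(0)=p$ and $\Phi_p^*\theta=\theta_0$ at $0$, and $\Phi_p^*J_0$ has deformation tensor $\vf_0=O(|x|^4)$ with $|\vf_0|\le\frac14$. The charts and their inverses are bounded in $C^\infty$ and depend measurably on $p$. In the rescaled chart $\Phi_p\circ\delta_h$ we then have
\begin{equation}\label{eq:background}
|\nabla^k\vf_0|\le C_kh^4\jx^4 .
\end{equation}
In any contact chart we identify a deformation tensor $u$ of $J_0$ with its component in the frame $Z+\vf_0\Zb$. Relative to the flat structure, the deformed structure then has deformation tensor
\begin{equation}\label{eq:mobius}
\vf=\frac{\vf_0+u}{1+\bar\vf_0u}.
\end{equation}

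For a tensor $u$ on $M$ let $|u|_{h,k}=\max_{i\le k}h^i\sup|\nabla^iu|$. An \emph{$h$-net} is a maximal $h$-separated set for the Carnot--Carath\'eodory distance $d$. As the homogeneous dimension is $4$, a sum over an $h$-net satisfies
\begin{equation}\label{eq:net}
\textstyle\sum_p(1+d(x,p)/h)^{-9/2}\le C .
\end{equation}
Fix $\zeta\in C_c^\infty(U)$ equal to $1$ near $0$, and let $\zeta_p=\zeta\circ\Phi_p^{-1}$. For a Schwartz function $K$ on $\HH$, let $K_{p,h}$ be $\zeta_p$ times the function, or deformation tensor, given by $K$ in the chart $\Phi_p\circ\delta_h$. The cutoff changes $K$ by $O(h^\infty)$ in the Schwartz topology.

A \emph{blow-up limit} of a family $u_h$ is a locally uniform limit on $\HH$ of the $u_{h_i}$, read in the charts $\Phi_{p_i}\circ\delta_{h_i}$, where $h_i\to0$ and $p_i$ converges. If every $|u_h|_{h,k}$ is bounded, such limits exist along subsequences and the convergence is in $C^\infty_{\rm loc}$. The transition maps between rescaled charts whose centers are $O(h)$ apart subconverge to rigid motions.

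\section{A CR Structure on the Sphere with Negative Obstruction Function}\label{sec:sphere}

\begin{proposition}\label{prop:seed}
The standard contact $3$-sphere carries a CR structure with $\cO<0$ everywhere.
\end{proposition}

The structure will be invariant under two different circle actions on the two solid tori $|z_2|\le|z_1|$ and $|z_1|\le|z_2|$. This reduces the problem to one about surfaces. For a metric $g$ with Gauss curvature $K$ put
\[
W(g)=-2\Delta(\Delta K+K^2),\qquad\Delta=\operatorname{div}\operatorname{grad}.
\]
If $A=0$ and $g$ is the metric on the space of Reeb orbits, then $R=K$ and $\cO=-\frac1{18}\nabla_\ob^2\nabla_1^2K$, which is a positive multiple of $W(g)$. We say that $g$ has \emph{profile} $\Theta$ on an annulus if $g=\Theta(y)^{-1}dy^2+\Theta(y)\,d\phi^2$ there, with $\phi\in\mathbb R/2\pi\mathbb Z$. In that case $K=-\frac12\Theta''$ and $\Delta f=(\Theta f')'$ for $f=f(y)$, so
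\begin{equation}\label{eq:P}
W=P'',\qquad\text{where } P=\Theta^2\Theta''''=-2\Theta^2K''.
\end{equation}
At a zero of $\Theta$ with $\Theta'=2$, the metric closes up smoothly to a disc.

\begin{lemma}\label{lem:double}
Let $g$ be a metric with $W(g)<0$ on a closed disc of area $2\pi a$. Suppose that $g$ has profile $\Theta$ near the boundary $y=a$, with $y<a$ inside. Suppose also that there is $b>a$ such that $m=\frac{b+a}{b-a}$ is an integer and
\begin{enumerate}
\item[(i)] the cubic Taylor polynomial of $\Theta$ at $a$ vanishes at $b$;
\item[(ii)] $3\Theta(a)+(b-a)\Theta'(a)=0$;
\item[(iii)] $P(a)+(b-a)P'(a)>0$.
\end{enumerate}
Then Proposition \ref{prop:seed} holds.
\end{lemma}

\begin{proof}
After scaling $g$ we have $a=\frac1{m+1}$ and $b=\frac1{m-1}$. On $S^3$ write $z_j=\sqrt{r_j}\,e^{i\phi_j}$. The action $(e^{is}z_1,e^{ims}z_2)$ is the Reeb flow of
\[
\frac{r_1d\phi_1+r_2d\phi_2}{r_1+mr_2}=d\phi_1+y\,d\phi,\qquad y=\frac{r_2}{r_1+mr_2},\quad\phi=\phi_2-m\phi_1 .
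\]
It is free on the solid torus $r_2\le r_1$, whose orbit space is the disc $y\le a$ with area form $dy\wedge d\phi$. By Moser's lemma we may identify this disc with the given one, preserving area and the coordinates near the boundary. Lifting the complex structure of $g$ gives a CR structure with $\cO<0$ on the solid torus.

Put
\[
\xi=\frac{y-a}{b-y}=\frac{m-1}{m+1}(r_2-r_1),\qquad \tilde\Theta(\xi)=\frac{\Theta(y)}{(b-y)^3}.
\]
Near the boundary the CR structure is spanned by $c\,\tilde\Theta\,\partial_\xi-i(r_1\partial_{\phi_2}-r_2\partial_{\phi_1})$ for a constant $c>0$. Extending it to $S^3$ by the involution $(z_1,z_2)\mapsto(z_2,z_1)$ therefore amounts to extending $\tilde\Theta$ evenly. By the chain rule, $\tilde P=\tilde\Theta^2\tilde\Theta^{(4)}$ is a positive constant times $P/(b-y)$, and $\tilde P''(\xi)$ is a positive multiple of $P''(y)$. So for any profile the sign of $\cO$ is that of
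\[
\tilde P''=\tilde\Theta^2\tilde\Theta^{(6)}+4\tilde\Theta\tilde\Theta'\tilde\Theta^{(5)}+(\tilde\Theta^2)''\tilde\Theta^{(4)} .
\]
Conditions (i)--(iii) say that $\tilde\Theta'''(0)=0$, $\tilde\Theta'(0)=0$ and $\tilde\Theta^{(5)}(0^-)>0$. The even extension is thus $C^4$, its fifth derivative is bounded, and its sixth derivative is a continuous function minus a positive multiple of the Dirac mass. Since $\tilde\Theta'(0)=0$, a sufficiently fine mollification preserves $\tilde P''<0$. We patch the mollified profile to the original one with a fixed cutoff, on a region where the latter is smooth.
\end{proof}

A rotationally symmetric disc cannot satisfy (iii), since $P$ would be concave with a double zero at the center. We use instead a nearly hyperbolic pair of pants with two of its ends capped off.

Let $(\Sigma,g_0)$ be the complete hyperbolic thrice punctured sphere. It has area $2\pi$, and it has profile $y^2$, $y>0$, near each puncture. Put
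\[
P_1=P_2=-(y+2)^2,\qquad P_3=1+10y-y^2 .
\]
Everything below is chosen invariant under an isometric involution exchanging the first two punctures.

\begin{lemma}\label{lem:core}
There is $v\in C^\infty(\Sigma)$, depending only on $y$ near the punctures, such that the first variation of $e^{2\epsilon v}g_0$ at $\epsilon=0$ satisfies $\dot W<0$ on $\Sigma$ and $\dot P=P_j$ near the $j$th puncture.
\end{lemma}

\begin{proof}
We have $\dot K=-(\Delta-2)v$ and $\dot W=2\Delta(\Delta-2)^2v$. Where $v=v(y)$, we have
\[
\dot P=2y^4((\Delta-2)v)'',\qquad\dot P'=2y^2((\Delta-2)^2v)' .
\]
Solve the ordinary differential equation $\dot P=P_j$ in each cusp, and extend the solutions to $v_0\in C^\infty(\Sigma)$. Then $\dot W(v_0)=-2$ in the cusps, and the divergence theorem gives $\int\dot W(v_0)=-2\pi\sum P_j'(0)=-4\pi$. So $\dot W(v_0)+2$ has compact support and integral zero. By conformal invariance, $2\Delta v_1=-2-\dot W(v_0)$ has a bounded solution. By the maximum principle, so do $(\Delta-2)v_2=v_1$ and $(\Delta-2)v_3=v_2$. Thus $\dot W(v_0+v_3)=-2$.

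Now separate variables in a cusp, where $\Delta=\partial_yy^2\partial_y+y^{-2}\partial_\phi^2$. The rotationally symmetric part of $v_1$ is constant, so that of $v_2$ is affine in $y$. Hence the symmetric part of $v_3$ contributes nothing to $\dot P$. The remaining parts of $v_1,v_2,v_3$ are $O(y^\infty)$ with all derivatives. We obtain $v$ from $v_0+v_3$ by cutting off the nonsymmetric part sufficiently far out in each cusp.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:seed}]
\emph{The pair of pants.} Doubling a hyperbolic pentagon with four right angles gives a hyperbolic metric $g_{\eta,\beta}$ with two boundary geodesics of length $2\pi\eta$ and one cone point of angle $2\pi\beta$. Its area is $2\pi(1-\beta)$. The first two ends have profile $y^2+\eta^2$, $y\ge0$, and the third has profile $y^2-\beta^2$, $y>\beta$. These metrics depend continuously on $(\eta,\beta)$ and converge to $g_0$, smoothly on compact sets, as $(\eta,\beta)\to0$.

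Fix $y_1>0$ so small that $v=v(y)$ and $\dot P=P_j$ for $y\le3y_1$. We regard the $g_{\eta,\beta}$ as metrics on the compact part $y\ge y_1/2$ of $\Sigma$, with the same coordinates $(y,\phi)$ on the collars $y\le3y_1$. For $\kappa\in[\frac25,1]$ put
\[
\epsilon=3\kappa\eta^3/\pi,\qquad g=e^{2\epsilon v}g_{\eta,\beta}.
\]
As $(\eta,\beta)\to0$ we have $W(g)=\epsilon(\dot W+o(1))<0$. On the collars, after a change of $y$ by $O(\epsilon)$, the metric $g$ has a profile within $O(\epsilon)$ of the hyperbolic one, and $P=\epsilon(P_j+o(1))$ with all derivatives. Using a fixed cutoff on $[y_1,2y_1]$, change $P$ so that it equals $\epsilon P_j$ near $y_1$. Then redefine $\Theta$ for $y\le2y_1$ by solving $\Theta''''=P/\Theta^2$. We still have $P''<0$, and the $3$-jet of $\Theta$ at $y_1$ is within $O(\eta^3)$ of the hyperbolic one. It remains to continue the profiles to $y<y_1$.

\emph{The two caps.} Let $y_2>0$ be small, and let $\chi$ be a cutoff with $\chi=1$ for $y\ge-y_2/2$ and $\chi=0$ for $y\le-y_2$. On the first two ends solve
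\begin{equation}\label{eq:cap}
\Theta''''=\epsilon\big(\chi P_1\Theta^{-2}-4(1-\chi)y^{-4}\big),\qquad -3\le y\le y_1 .
\end{equation}
Suppose $\eta\le y_2$. As long as $\Theta\ge\frac12(y^2+\eta^2)$ and $y\ge-y_2$, we have $|\Theta''''|\le C\eta^3(y^2+\eta^2)^{-2}$. Taylor's formula at $y_1$ then gives
\[
|\Theta-y^2-\eta^2|\le C\big(\eta^3\log(1/\eta)+\max(-y,0)^3\big),
\]
with $C$ independent of $y_2$. We fix $y_2$ with $Cy_2<\frac14$. By continuity, these bounds hold on all of $[-y_2,y_1]$ for small $\eta$. Beyond $-y_2$ the equation is linear.

In particular $\Theta/(y^2+\eta^2)\to1$ where $y=O(\eta)$. Since $P_1(0)=-4$ and $\int(y^2+\eta^2)^{-2}dy=\pi/(2\eta^3)$, dominated convergence shows that $\Theta''''$ tends to $-6\kappa$ times the Dirac mass as $\eta\to0$. Therefore
\[
\Theta\longrightarrow y^2+\kappa y^3\qquad\text{in }C^\infty([-3,-y_2/2]).
\]
So the first zero $y_*$ of $\Theta$ tends to $-1/\kappa$, and $\Theta'(y_*)\to1/\kappa$. By \eqref{eq:cap},
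\[
P/\epsilon=\chi P_1-4(1-\chi)\Theta^2y^{-4},
\]
and the right side equals $P_1$ if $\Theta=y^2+\frac12y^3$. Hence $P''<0$ on $[y_*,y_1]$ when $\kappa$ is close to $\frac12$ and $\eta$ is small.

\emph{The third end.} Here we solve $\Theta''''=\epsilon P_3\Theta^{-2}$ on $[2\beta,y_1]$, so that $P''<0$. For fixed $\beta$ we have $\Theta\to y^2-\beta^2$ as $\eta\to0$. Conditions (i)--(iii) of Lemma \ref{lem:double} are invariant under $y\mapsto\mathrm{const}-y$, so we may impose them on a pair $(a',b')$ in the present coordinate. For the limiting profile, (i) and (ii) read
\[
b'^2=\beta^2,\qquad a'^2+2a'b'=3\beta^2 ,
\]
and $(3\beta,-\beta)$ is a nondegenerate solution. For small $\eta$ there is thus a nearby solution $(a',b')$, continuous in the parameters. It satisfies (iii) when $\beta$ is small, because $P_3(0)=1$.

Cut the third end along $y=a'$ and the first two along $y=y_*$. We obtain a disc, possibly with two cone points. Counting areas, the numbers $a,b$ that correspond to $a',b'$ tend to $1+\frac2\kappa-3\beta$ and $1+\frac2\kappa+\beta$.

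\emph{Choice of parameters.} Fix a large integer $m$, and let $(\kappa,\beta)$ range over a small closed disc centered at $(\frac12,\frac5{2m+1})$. Uniformly on this disc, as $\eta\to0$,
\[
\Big(\Theta'(y_*),\frac{b+a}{b-a}\Big)\longrightarrow\Big(\frac1\kappa,\frac{1+2/\kappa-\beta}{2\beta}\Big).
\]
The limit is a diffeomorphism onto its image and sends the center to $(2,m)$. By degree theory, the left side takes the value $(2,m)$ when $\eta$ is small. For these parameters both caps are smooth, and Lemma \ref{lem:double} applies.
\end{proof}

\section{Negative Obstruction Function on a General Contact Manifold}\label{sec:spread}

\begin{proof}[Proof of Theorem \ref{thm:negative}]
By Lemma \ref{lem:normal} we may assume that the structure of Proposition \ref{prop:seed} agrees with the standard one up to $O(|x|^4)$ at some point. Send that point to infinity by the Cayley transform, under which the standard contact form is comparable to $\jx^{-4}\theta_0$. We obtain $\vf_*$ on $\HH$ with
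\[
\sup|\vf_*|<1,\qquad|\nabla^k\vf_*|\le C_k\jx^{-4-k},\qquad\cO[\vf_*]\le-c_1\jx^{-12},
\]
where $c_1>0$. For small $r$ let $\vf_r=(\chi\circ\delta_r)(\vf_*\circ\delta_{1/r})$, where $\chi$ is a cutoff equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. Then $|\nabla^k\vf_r|\le C_kr^4(r+|x|)^{-4-k}$. Moreover
\begin{equation}\label{eq:tail}
L\vf_r\le Cr^8|x|^{-6}\qquad\text{for }|x|\ge\tfrac12 .
\end{equation}
Indeed, for $|x|\le1/r$ we have $L\vf_r=\cO[\vf_r]+O(r^8|x|^{-8})$ and $\cO[\vf_r]<0$. For $|x|\ge1/r$ we have $|L\vf_r|\le Cr^4|x|^{-10}$.

Let $\vf$ be a sum of copies of $\vf_r$, moved by rigid motions, whose centers are $1$-separated and come within distance $1$ of every point. Fix $x$, and write $\vf=\vf'+\vf''$, where $\vf'$ is a copy with nearest center. Let $s\le2$ be $r$ plus the distance from $x$ to that center. All other centers are at distance at least $\frac12$ from $x$. So at $x$ the derivatives of $\vf''$ are $O(r^4\log\frac1r)$, and $L\vf''\le Cr^8$ by \eqref{eq:tail}. Dilate by $s$, so that the $6$-jet of $\vf'$ becomes $O(r^4s^{-4})$, and apply Taylor's formula. By \eqref{eq:scale}, at $x$,
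\begin{align*}
\cO[\vf]&=\cO[\vf']+L\vf''+s^{-6}\,O\big(r^8s^{-4}\log\tfrac1r+r^8\log^2\tfrac1r\big)\\
&\le-c_1r^6s^{-12}+Cr^8s^{-10}\log^2\tfrac1r .
\end{align*}
For small $r$ this is bounded above by a negative constant. Also $\sup|\vf|\le\sup|\vf_*|+o(1)$ as $r\to0$.

Fix such an $r$. On $M$ consider the deformation tensor $\sum_p(\vf_r)_{p,h}$, summed over an $h$-net. All its blow-up limits are sums of the kind just considered. By \eqref{eq:scale} and \eqref{eq:background}, the corresponding structure has $\cO<0$ for small $h$. The supremum of the deformation tensor is then at most $c=\frac12(1+\sup|\vf_*|)$. Its $L^1$ norm is at most $C\|\vf_r\|_{L^1}=O(r^4\log\frac1r)$, which is as small as we please.
\end{proof}

\section{Approximate Solvability}\label{sec:approx}

From now on we fix a closed CR manifold $(M,H,J_0)$ and a contact form $\theta$, with obstruction function $\cO_0<0$. The parameter $h$ runs through the numbers $N^{-1/2}$, with $N$ a large integer. Let $F_h(u)$ be the obstruction function, with respect to $\theta$, of the structure with deformation tensor $h^3u$.

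We use the following theorem of Ibort, Mart\'inez-Torres and Presas \cite{IMP}; see also \cite[\S2.3]{Pre} and \cite{Gir}. Let a Hermitian line bundle over $M$ with a unitary connection $\nabla$ be given, and put $\nabla^h=\nabla-ih^{-2}\theta$. Then for small $h$ there are sections $s_h$ with
\begin{equation}\label{eq:IMP}
|s_h|+h|\nabla^hs_h|+h^2|\nabla^h\nabla^hs_h|+|\nabla_\ob s_h|\le C,\qquad|s_h|+h|\nabla_1s_h|\ge C^{-1},
\end{equation}
where $C$ is independent of $h$. We apply this to the bundle of deformation tensors. By \eqref{eq:IMP}, blow-up limits $s$ of $s_h$ exist along subsequences, and they are waves with $|s|\le C$ and $|s|+|Zs|\ge C^{-1}$.

\begin{proposition}\label{prop:approx}
There are deformation tensors $\sigma_h$ and a constant $C_0$ with the following properties. For every $k$, $|\sigma_h|_{h,k}$ is bounded and $|F_h(\sigma_h)|_{h,k}\to0$ as $h\to0$. Every blow-up limit of $\sigma_h$ is a wave $\sigma$ with
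\begin{equation}\label{eq:trans}
|\sigma|\le C_0,\qquad|\sigma|+|Z\sigma|\ge C_0^{-1}.
\end{equation}
\end{proposition}

\begin{proof}
Let $K$ be a rotation invariant Schwartz function on $\HH$. For a function or deformation tensor $u$ on $M$ put
\[
u\star K=h^{-4}\int_Mu(p)\,K_{p,h}\;(\theta\wedge d\theta)(p),
\]
where $u(p)$ is read in the chart $\Phi_p$. Then $|u\star K|_{h,k}\le C_k\sup|u|$. On blow-up limits of bounded families, $\star$ becomes group convolution. On functions independent of $t$ this is convolution on $\C$ with a radial Schwartz function, and every such function arises from some $K$.

\emph{Adjusting the amplitude.} Let $\ell$ be large. Choose an operator $\mathsf m$ of the above form, with nonnegative kernel, that induces convolution with $\ell^{-2}\phi(z/\ell)$. Here $\phi\in C_c^\infty(\C)$ is radial and nonnegative, with integral $1$. The mean of $|s|^2$ over unit discs is bounded below, uniformly over all blow-up limits $s$ of $s_h$. So for small $h$ the function
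\[
b_h=\Big(\mathsf m\Big(\frac{-3\cO_0}{\mathsf m|s_h|^2}\Big)\Big)^{1/2}
\]
lies between positive constants independent of $\ell$. In a blow-up limit $\cO_0$ is constant, and $b_h$ becomes a function $b(z)$ with derivatives $O(1/\ell)$. For a Schwartz function $f$ on $\C$,
\begin{equation}\label{eq:mean}
\int_\C b^2|s|^2f=-3\cO_0\int_\C\frac{\mathsf m(|s|^2f)}{\mathsf m|s|^2},
\end{equation}
and the last integrand is a weighted mean of $f$ over a disc of radius $O(\ell)$.

Let $K_0=\int\varrho(\tau)e^{i\tau t-\tau|z|^2/2}\,d\tau$, with $\varrho\in C_c^\infty(0,\infty)$. This is a Schwartz function with $\Zb K_0=0$. By the mean value property and left invariance, we can normalize $\varrho(1)$ so that $s*K_0=s$ for all waves $s$. Put $\sigma_h'=(b_hs_h)\star K_0$. Its blow-up limits are the waves $\sigma=(bs)*K_0$, and $\sigma=bs+O(1/\ell)$ together with first derivatives. So \eqref{eq:trans} holds for large $\ell$, with $C_0$ independent of $\ell$.

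Now expand $F_h(\sigma_h')$ by Taylor's formula at $J_0$. By \eqref{eq:background} and $\Zb K_0=0$, the linearization of $F_h$ at $0$ sends each constant multiple of $K_{p,h}$ to a function of size $O(h^3\cdot h^{-6}\cdot h^4)$, in the Schwartz topology of its chart. The linear term is therefore $O(h)$ in every norm $|\cdot|_{h,k}$. The quadratic term is bounded in these norms, and the remainder is $O(h^3)$. By Lemma \ref{lem:second}, the blow-up limits of $e_h=F_h(\sigma_h')$ are
\[
e=\cO_0+\tfrac13\big(|\sigma|^2+\re\partial_zG\big).
\]
They are independent of $t$, and their derivatives are bounded independently of $\ell$.

\emph{Removing the oscillation.} Let $f$ be a real radial Schwartz function on $\C$ whose Fourier transform is $1$ near $0$, and put $f_a=a^{-2}f(\cdot/a)$. By \eqref{eq:mean}, $e*f_{\ell^2}=O(1/\ell)$. Also $e-e*f_{1/\ell}=O(1/\ell)$. Both estimates hold for each derivative as well. The Fourier transform of $f_{1/\ell}-f_{\ell^2}$ vanishes near $0$, so this function equals $\frac19\partial_z^4\partial_{\bar z}^4f'$ for a real radial Schwartz function $f'$. Choose $K_1$ inducing convolution with $f'$, and put
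\[
\sigma_h=\sigma_h'-h^5\nabla_1^2(e_h\star K_1).
\]
The new term is $O(h^3)$ in every norm $|\cdot|_{h,k}$, so $\sigma_h$ and $\sigma_h'$ have the same blow-up limits. The blow-up limits of $F_h(\sigma_h)$ are
\[
e-LZ^2(e*f')=e-e*f_{1/\ell}+e*f_{\ell^2}=O(1/\ell).
\]
Thus $\limsup_{h\to0}|F_h(\sigma_h)|_{h,k}\le C_k/\ell$ and $\limsup_{h\to0}|\sigma_h|_{h,k}\le C_k$, with $C_k$ independent of $\ell$. The proposition follows by letting $\ell\to\infty$ sufficiently slowly as $h\to0$.
\end{proof}

\section{The Linear Theory on the Heisenberg Group}\label{sec:model}

As on the sphere, the flat operator $L$ has an infinite dimensional cokernel. In this section we show that the term $B_Q$ of \eqref{eq:lin}, applied to solutions of the flat equation, makes up for it.

A \emph{model} is a pair $(q,E_1)$, consisting of a function and a differential operator on $\HH$, of one of the following two types.
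\begin{enumerate}
\item[(I)] The function $q$ is a wave, and $E_1$ is a polynomial in $Z,\Zb$ whose coefficients are linear combinations of the $\nabla^kq$ and $\nabla^k\bar q$.
\item[(II)] We have $q=a+bz+c\bar z\not\equiv0$ with $|c|\le\frac12|b|$, and $E_1$ has polynomial coefficients.
\end{enumerate}
Let $\mathcal T$ be the space of pairs $(\psi,\chi)$ of complex Schwartz functions with $\Zb^2\psi=0$, and put
\[
\mathcal L(\psi,\chi)=L\chi+\tfrac23\re\big(Z^2E_1\psi+B_q\psi\big).
\]
Let $X^n$ be the completion of the real Schwartz functions in the norm $\max_{k\le n}\sup\jx^{9/2}|\nabla^ke|$.

\begin{proposition}\label{prop:dense}
For a model of type {\rm(I)}, $\mathcal L(\mathcal T)$ is dense in $X^n$. For a model of type {\rm(II)}, its closure contains every $e\in X^n$ with $\int e=0$.
\end{proposition}

\begin{proof}
Let $f$ be a bounded functional on $X^n$ that vanishes on $\mathcal L(\mathcal T)$. It is a real tempered distribution. By the Hahn--Banach theorem it suffices to show that $f$ is constant, and that it is zero in case (I).

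Let $\hat g(z,\tau)$ denote the Fourier transform in $t$. Under it $\Lambda$, $Z$ and $\Zb$ become $\tau$, $\partial_z-\frac\tau2\bar z$ and $\partial_{\bar z}+\frac\tau2z$. We say that an equation holds \emph{for $\tau>\tau_0$} if its transform holds there. We need three facts about a tempered distribution $g$.

(a) \emph{If $Zg=0$ for $\tau>0$, then $g=0$ for $\tau>0$.} Indeed, $G=e^{-\tau|z|^2/2}\hat g$ is antiholomorphic in $z$. Pair $\hat g$ with $\varrho(\tau)e^{-\tau|z|^2/2}\phi(z-z_0)$, where $\varrho\in C_c^\infty(0,\infty)$ and $\phi$ is a radial bump function. This shows that $\langle G(z_0,\cdot),\varrho\rangle\to0$ as $z_0\to\infty$, and Liouville's theorem applies.

(b) \emph{Let $\tau_0\ge0$. Suppose that $\Zb^2g=0$ for $\tau>\tau_0$, and that $g$ is orthogonal to all Schwartz solutions of $\Zb^2\psi=0$ whose $\tau$-support is compact in $(\tau_0,\infty)$. Then $g=0$ for $\tau>\tau_0$.} Suppose first that $\Zb g=0$ there. Then $e^{\tau|z|^2/2}\hat g$ is holomorphic in $z$, and testing with $\hat\psi=\varrho(\tau)z^ke^{-\tau|z|^2/2}$ shows that its Taylor coefficients vanish. In general, these test functions also satisfy $\Zb^2Z\psi=0$. So the argument applies first to $\Zb g$ and then to $g$.

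(c) \emph{In case {\rm(II)} with $c\ne0$, let $Y=q\Lambda+cZ$. If $\Zb g=Yg=0$ for $\tau>0$, then $g=0$ for $\tau>0$.} The two equations give $\hat g=e^{-\tau S(z)}G(\tau)$, where $S=\frac12|z|^2+(az+\frac12bz^2)/c$. Near a ray on which $bz^2/c<0$ we have $\re S\le-\frac12|z|^2+O(|z|)$, because $|b|\ge2|c|$. Hence $\varrho(\tau)e^{\tau S(z)}\phi(z-z_0)\to0$ in the Schwartz space as $z_0\to\infty$ along this ray. Pairing with $\hat g$ gives $G=0$.

We now turn to $f$. Taking $\psi=0$ gives $Z^4\Zb^2f=0$. By (a), $u=\Zb f$ satisfies $\Zb u=0$ for $\tau>0$. Let $\tau_0=1$ in case (I) and $\tau_0=0$ in case (II). If $\psi$ is as in (b), then $E_1\psi$ has compact $\tau$-support in $(0,\infty)$, so $Z^2E_1\psi$ is orthogonal to $f$. As we may replace $\psi$ by $i\psi$, it follows that every such $\psi$ is orthogonal to
\begin{equation}\label{eq:Bstar}
B_q^*f=q(2Zu+\Lambda f)+(Zq)u-(\Zb q)Zf+(\Lambda q)f .
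\end{equation}
Put $c=0$ in case (I), so that $\Zb q=c$ in both cases. Using $\Zb Z=Z\Zb-\Lambda$ we find, for $\tau>\tau_0$,
\begin{equation}\label{eq:ZBstar}
\Zb B_q^*f=c(Zu+2\Lambda f)-q\Lambda u,\qquad\Zb^2B_q^*f=0 .
\end{equation}
By (b), $B_q^*f=0$ for $\tau>\tau_0$.

Suppose that $c=0$. Then $q\Lambda u=0$ for $\tau>\tau_0$. Since $e^{\tau|z|^2/2}\hat u$ is holomorphic in $z$, this forces $u=0$ for $\tau>0$. Now $e^{\tau|z|^2/2}\hat f$ is holomorphic in $z$ too, and \eqref{eq:Bstar} reduces to $q(\Lambda+\tau_0)f$. So $f=0$ for $\tau>0$.

Suppose that $c\ne0$. By \eqref{eq:ZBstar}, $2c\Lambda f=q\Lambda u-cZu$ for $\tau>0$. Applying $2c\Lambda$ to \eqref{eq:Bstar} and eliminating $f$ gives
\[
0=q^2\Lambda^2u+2cq\Lambda Zu+bc\Lambda u+c^2Z^2u=Y^2u .
\]
Since $[\Zb,Y]=0$, two applications of (c) give $u=0$, and hence $f=0$, for $\tau>0$.

As $f$ is real, $\hat f$ is supported on $\tau=0$ in all cases. So $f$ is a finite sum $\sum t^jf_j(z)$. By descending induction on $j$, the equation $Z^4\Zb^2f=0$ shows that $\partial_z^4\partial_{\bar z}^2f_j$ is a polynomial, and hence that $f_j$ is one. For $\phi\in C_c^\infty(\HH)$ the functions $\ell^{-9/2}\phi\circ\delta_{1/\ell}$ stay bounded in $X^n$ as $\ell\to\infty$. Testing against them shows that the polynomial $f$ is constant. In case (I), $B_q^*f=fq$ is then orthogonal to all Schwartz solutions of $\Zb^2\psi=0$, so $f=0$ by (b) with $\tau_0=0$.
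\end{proof}

\section{Solving the Linearized Equation One Scale at a Time}\label{sec:linear}

In this section and the next, constants are independent of $h$ unless stated otherwise. We put $h_j=2^{-j}h$.

We first introduce a Littlewood--Paley decomposition. Let $\phi$ be a real Schwartz function on $\HH$ with integral $1$ and all other moments zero, and let $\phi_r=r^{-4}\phi\circ\delta_{1/r}$. Take a finite partition of unity $\chi_a$ subordinate to Darboux charts, and cutoffs $\tilde\chi_a$ equal to $1$ on the support of $\chi_a$. Put
\[
S_jg=\sum_a\tilde\chi_a\big((\chi_ag)*\phi_{h_j}\big),\qquad\Pi_0=S_0,\qquad\Pi_j=S_j-S_{j-1}.
\]
Then $g=\sum\Pi_jg$ for continuous $g$. Taylor's inequality on $\HH$ \cite[Ch.~1]{FS} gives
\[
|\Pi_ig|_{h_i,k}\le c_{k,n}\min(1,2^{(j-i)n})\,|g|_{h_j,n}
\]
for all $i,j,k,n\ge0$, with constants $c_{k,n}\ge1$. Define
\[
[g]_j=\sup_k\frac{|g|_{h_j,k}}{\max_{n\le k}c_{k,n}},\qquad\|g\|_s=\sum_{j\ge0}2^{js}[\Pi_jg]_j .
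\]
Then $[\Pi_jg]_j\le\sup|g|$. Summing two geometric series we get, for integers $s\ge1$ and $j\ge0$,
\begin{equation}\label{eq:LP}
C^{-1}\sup|g|\le\|g\|_s\le C_s2^{js}|g|_{h_j,s+1}.
\end{equation}

Next we record a nondegeneracy property. Let $|w|_{h,6}\le\epsilon_0$, and consider the structure with deformation tensor $h^3(\sigma_h+w)$ in the chart $\Phi_p\circ\delta_h$. Normalize it by Lemma \ref{lem:normal}, with $\Psi$ supported in the unit ball. Then $\Psi=\mathrm{id}+O(h^3)$ in every $C^k$ norm. Let $\tilde\vf$ be the resulting deformation tensor on $\HH$, and put $\tilde Q=h^{-3}Q[\tilde\vf]$. By \eqref{eq:background}, Lemma \ref{lem:second} and the invariance of $Q$, the $1$-jet of $\tilde Q$ at $0$ is within $O(\epsilon_0)+o(1)$ of that of a wave satisfying \eqref{eq:trans}. We fix $\epsilon_0\le1$ and $h_*$ so small that, for $h\le h_*$ and all $p$,
\begin{equation}\label{eq:nondeg}
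|\tilde Q(0)|+|Z\tilde Q(0)|\ge\frac1{2C_0},\qquad|\Zb\tilde Q(0)|\le\frac1{4C_0}.
\end{equation}
Call a smooth deformation tensor $w$ \emph{$(j,n)$-admissible} if
\[
|w|_{h,6}\le\epsilon_0\qquad\text{and}\qquad h^k|\nabla^kw|\le2^{j(k-6)}\quad\text{for }7\le k\le n+8 .
\]

\begin{proposition}\label{prop:linear}
For each $n\ge9$ there are $j_n$ and constants $C_{n,k}$ with the following property. Suppose that either
\begin{enumerate}
\item[(I)] $n=9$, $j<j_9$, $w=0$ and $h$ is sufficiently small; or
\item[(II)] $j\ge j_n$, $w$ is $(j,n)$-admissible and $h\le h_*$.
\end{enumerate}
Then for every real $g$ with $[g]_j\le1$ there is a deformation tensor $v$ such that
\begin{equation}\label{eq:linear}
\begin{aligned}
|v|_{h_j,k}&\le C_{n,k}&&\text{for all }k,\\
\|DF_h(\sigma_h+w)v-g\|_s&\le\tfrac182^{js}&&\text{for }9\le s\le n .
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
Case (II) is settled first and determines $j_9$, but the arguments are parallel and we give them together. Put $r=1$ in case (I) and $r=2^{-j}$ in case (II). By a \emph{degenerating sequence} we mean a sequence of data $(h,j,w,p)$ with $h\to0$ in case (I), and with $j\to\infty$ in case (II).

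\emph{Step 1: charts.} For $p\in M$ we define a chart $\Xi_p$ and a number $\mu$. In case (I) let $\Xi_p=\Phi_p\circ\delta_h$ and $\mu=1$. In case (II) let $\Xi_p=\Phi_p\circ\delta_h\circ\Psi\circ\delta_r$ and $\mu=|\tilde Q(0)|+r$. Put $\lambda=h^3r^4\mu$. In the chart $\Xi_p$, write the structure defined by $h^3(\sigma_h+w)$ as $\vf=\lambda\hat\vf$. We claim that
\begin{equation}\label{eq:growth}
|\nabla^k\hat\vf|\le C_n\jx^{10}\qquad(k\le n+8).
\end{equation}
We also claim that every degenerating sequence has a subsequence along which $\hat\vf$ converges to a wave in case (I) and to a polynomial in case (II), and along which $\lambda^{-1}Q[\vf]$ converges to a function $q$ of the corresponding type.

In case (I) this follows from \eqref{eq:background}, Proposition \ref{prop:approx} and Lemma \ref{lem:second}. In case (II), admissibility gives $h^{-3}|\nabla^k\tilde\vf|\le C_n\max(1,r^{6-k})\jx^4$. By Lemma \ref{lem:normal} and Taylor's inequality,
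\[
\hat\vf=\frac{\overline{\tilde Q(0)}}{4\mu}\,\bar z^4+\frac r\mu\,T_5+O(r\jx^{10}),
\]
together with $n+8$ derivatives, where $T_5$ is a polynomial of weight $5$ with bounded coefficients. This gives \eqref{eq:growth} and a polynomial limit. The second derivatives of $\tilde Q$ are bounded near $0$, so $\lambda^{-1}Q[\vf]=\mu^{-1}\tilde Q\circ\delta_r$ subconverges to $a+bz+c\bar z$, where
\[
(a,b,c)=\lim\mu^{-1}\big(\tilde Q(0),\,rZ\tilde Q(0),\,r\Zb\tilde Q(0)\big).
\]
If $\tilde Q(0)$ stays away from $0$, then $|a|=1$ and $b=c=0$. If $\tilde Q(0)\to0$, then \eqref{eq:nondeg} gives $|c|\le\frac12|b|$ and $|a|+2C_0|b|\ge1$. This proves the claims.

\emph{Step 2: the limit of the linearized operator.} Write $\Xi_p^*\theta=(hr)^2e^\Upsilon\theta_0$, and let $\vf_0$ represent $J_0$ in this chart. The functions $\Upsilon$ and $\vf_0$ have uniformly bounded derivatives of all orders, since $\Psi$ does. For $(\psi,\chi)\in\mathcal T$ let $v_p$ be the deformation tensor given in the chart by
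\[
v_p=h^3r^6(1-|\vf_0|^2)\,\zeta_p\,(\lambda^{-1}\psi+\chi).
\]
Since $h^3r^6/\lambda=r^2/\mu\le1$, it is uniformly bounded in the Schwartz topology for a fixed pair $(\psi,\chi)$.

Differentiating \eqref{eq:mobius}, we see that $e^{3\Upsilon}DF_h(\sigma_h+w)v_p$ is the operator \eqref{eq:lin} for $\vf$ and $\theta_0$, applied to
\[
\gamma\,\zeta_p\,(\lambda^{-1}\psi+\chi),\qquad\gamma=\frac{(1-\bar\vf_0\vf)^2}{1-|\vf|^2}.
\]
Along a subsequence of a degenerating sequence, $\lambda\to0$ and $\vf_0$ tends to a constant, which is zero in case (I). By Step 1,
\[
E\circ\gamma=\tfrac16\Zb^4+\lambda(E_1+o(1)),\qquad\nabla_1^2+iA=Z^2+o(1),\qquad\lambda^{-1}B_Q=B_q+o(1),
\]
where $(q,E_1)$ is a model of the corresponding type. The coefficients converge locally with $n+1$ derivatives, and have uniform polynomial growth by \eqref{eq:growth}. The cutoff is negligible, because $\zeta_p=1$ for $|x|\le(Chr)^{-1}$ while $\lambda^{-1}\le(hr)^{-5}$. Since $\Zb^4\psi=0$, we conclude that
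\begin{equation}\label{eq:conv}
e^{3\Upsilon}DF_h(\sigma_h+w)v_p\longrightarrow\mathcal L(\psi,\chi)\qquad\text{in }X^{n+1}.
\end{equation}

\emph{Step 3: uniform local solvability.} Let $\eta>0$, and let $\mathcal C\subset X^{n+1}$ be compact. In case (II) assume that its elements have integral zero. We claim that there is a finite set $\mathcal T_0\subset\mathcal T$ with the following property, for small $h$ in case (I) and for large $j$ in case (II). For all data and all $e\in\mathcal C$, some pair in $\mathcal T_0$ brings the left side of \eqref{eq:conv} within $\eta$ of $e$.

To see this, enumerate a countable dense subset of $\mathcal T$. If the claim were false, there would be a degenerating sequence and elements $e_i\in\mathcal C$ such that the first $i$ pairs all fail for the $i$th data and $e_i$. Passing to a subsequence, \eqref{eq:conv} would then contradict Proposition \ref{prop:dense}.

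\emph{Step 4: summation.} Write $g=\sum g_p$, using a partition of unity at scale $hr$ indexed by an $hr$-net. In the charts $\Xi_p$, the functions $e_p=e^{3\Upsilon}g_p$ lie in a fixed bounded subset of $C_c^\infty(\HH)$, which is precompact in $X^{n+1}$.

In case (II) we subtract $(\int e_p)\,2^{-4l}\phi'\circ\delta_{2^{-l}}$ from $e_p$, where $\phi'\in C_c^\infty(\HH)$ has integral $1$ and $l\le j$. This makes the integrals vanish. It changes $g$ by a function $g'$ with $|g'|_{h_{j-l},n+1}\le C_n$, since at most $C2^{4l}$ of the subtracted terms overlap. By \eqref{eq:LP} we can fix $l$, depending only on $n$, so that $\|g'\|_s\le\frac1{16}2^{js}$ for $9\le s\le n$. In case (I) put $g'=0$.

Now apply Step 3 to each $e_p$, and let $v=\sum v_p$. Only finitely many pairs $(\psi,\chi)$ occur. So \eqref{eq:net} gives the bounds on $v$, and also
\[
|DF_h(\sigma_h+w)v-g+g'|_{hr,n+1}\le C_n\eta .
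\]
For small $\eta$, \eqref{eq:linear} follows from \eqref{eq:LP}.
\end{proof}

\section{General Existence Result}\label{sec:exist}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
We may assume that $C_{n,k}$ increases with $n$ and $k$. Put $C_*=C_{9,17}$. Choose a nondecreasing sequence $n(j)\to\infty$, equal to $9$ for $j\le j_9$, that grows so slowly that
\[
j\ge j_{n(j)}\quad(j\ge j_9),\qquad C_{n(j),\,n(j)+8}\le2^jC_*\quad(j\ge0).
\]
We shall fix a small $\epsilon>0$ and then take $h$ small. Write $F=F_h$ and $\sigma=\sigma_h$. Let $\mathcal K$ be the set of sequences $(g,v_0,v_1,\dots)$, consisting of a real continuous function and smooth deformation tensors, such that
\[
\|g\|_9\le\epsilon,\qquad|v_j|_{h_j,k}\le C_{n(j),k}\,\epsilon\,2^{-9j}\quad\text{for all }j,k .
\]
This is a compact convex subset of $C^0\times\prod_jC^\infty$.

\emph{Estimates on $\mathcal K$.} Put $v_{<j}=\sum_{i<j}v_i$. Summing the bounds $h^k|\nabla^kv_i|\le C_{n(i),k}\,\epsilon\,2^{i(k-9)}$ gives
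\[
|v_{<j}|_{h,6}\le2C_*\epsilon,\qquad h^k|\nabla^kv_{<j}|\le2C_*\epsilon\,2^{j(k-6)}\quad(7\le k\le n(j)+8).
\]
So $v_{<j}$ is $(j,n(j))$-admissible if $2C_*\epsilon\le\epsilon_0$. Let $w_j=0$ for $j<j_9$ and $w_j=v_{<j}$ otherwise, and put
\[
N_j=F(\sigma+v_{<j}+v_j)-F(\sigma+v_{<j})-DF(\sigma+w_j)v_j .
\]
In charts at scale $h_j$, \eqref{eq:scale} shows that the second derivative of $F$ has size $h_j^{-6}h^6=2^{6j}$. By Taylor's formula and \eqref{eq:LP},
\begin{equation}\label{eq:quad}
\|N_j\|_s\le C_s2^{j(s+6)}|v_j|_{h_j,s+7}^2\qquad(j\ge j_9,\ 9\le s\le n(j)).
\end{equation}
In the same way $\|N_j\|_9\le C\epsilon^2$ for $j<j_9$. Since $|v_j|_{h_j,16}\le C_*\epsilon2^{-8j}$, we get $\sum_j\|N_j\|_9\le C\epsilon^2$.

\emph{The fixed point.} Given a point of $\mathcal K$, put $a_j=[\Pi_jg]_j\le\epsilon2^{-9j}$. Consider all sequences $(v_j^+)$ such that, with $e_j=DF(\sigma+w_j)v_j^+-\Pi_jg$,
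\begin{equation}\label{eq:step}
|v_j^+|_{h_j,k}\le C_{n(j),k}\,a_j\quad\text{for all }k,\qquad\|e_j\|_s\le\tfrac182^{js}a_j\quad(9\le s\le n(j)).
\end{equation}
Such sequences exist by Proposition \ref{prop:linear}. For each of them put
\begin{equation}\label{eq:gplus}
g^+=-F(\sigma)-\sum_j(e_j+N_j).
\end{equation}
Then $\|g^+\|_9\le\|F(\sigma)\|_9+\frac18\epsilon+C\epsilon^2$. We fix $\epsilon$ with $C\epsilon\le\frac14$. By Proposition \ref{prop:approx} and \eqref{eq:LP}, $\|g^+\|_9\le\epsilon$ for all small $h$.

We have thus assigned to each point of $\mathcal K$ a nonempty set of points $(g^+,v_0^+,\dots)$ of $\mathcal K$. This set is convex, because \eqref{eq:step} is a convex condition and $g^+$ is affine in $(v_j^+)$. The assignment has closed graph. Indeed $a_j$ is continuous in $g$, the norms $\|\cdot\|_s$ are lower semicontinuous on $C^0$, and the series \eqref{eq:gplus} converges in $C^0$ uniformly over $\mathcal K$. By the Kakutani--Fan--Glicksberg theorem \cite{Fan,Gli}, a set-valued map with these properties on a compact convex subset of a locally convex space has a fixed point. At a fixed point,
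\[
F(\sigma+v_{<i})=F(\sigma)+\sum_{j<i}(\Pi_jg+e_j+N_j)\longrightarrow0\qquad\text{as }i\to\infty .
\]

\emph{Smoothness.} In this step $h$ is fixed and constants may depend on it. Let $s\ge9$. By \eqref{eq:step}, $|v_j|_{h_j,s+7}\le2^jC_*a_j$ for large $j$. Since $a_j\le\epsilon2^{-9j}$, \eqref{eq:quad} and \eqref{eq:step} give
\[
\|e_j+N_j\|_{s'}\le\tfrac142^{js'}a_j\qquad\text{for }s'\in\{9,s\}\text{ and all large }j .
\]
The finitely many other terms of \eqref{eq:gplus} are smooth. For $T>0$ let $\omega_j=\min(2^{js},T2^{9j})$. Every function $e$ satisfies $\sum_i\omega_i[\Pi_ie]_i\le\min(\|e\|_s,T\|e\|_9)$. Applying this to each term of \eqref{eq:gplus} gives
\[
\sum_j\omega_ja_j\le C+\tfrac14\sum_j\omega_ja_j ,
\]
with $C$ independent of $T$. The sums are finite because $\|g\|_9\le\epsilon$. Letting $T\to\infty$ shows that $\|g\|_s<\infty$. So $a_j$ decays faster than any power of $2^{-j}$, and $v=\sum v_j$ converges with all horizontal derivatives. Hence $v$ is smooth, and $F(\sigma+v)=0$.

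\emph{Conclusion.} For each small $h$, the deformation tensor $h^3(\sigma_h+v)$ defines a smooth obstruction flat CR structure. Its horizontal derivatives of order at most $2$ are $O(h)$, so these structures converge to $J_0$ in $C^1$. Since $|v|_{h,6}\le\epsilon_0$, \eqref{eq:nondeg} holds at every point. Thus $|\nabla_1Q|>|\nabla_\ob Q|$ wherever $Q=0$, and $Q$ is transverse to the zero section. Finally, \eqref{eq:nondeg} and the bound on $\nabla^2\tilde Q$ show that the mean of $h|Q|$ over every ball of radius $h$ is bounded below. Hence $\int_M|Q|\,\theta\wedge d\theta\ge(Ch)^{-1}\to\infty$.
\end{proof}

\end{document}
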